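\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\RR{\mathbb R}\def\EE{\mathbb E}\def\PP{\mathbb P}\def\QQ{\mathbb Q}
\def\cH{\mathcal H}\def\cM{\mathcal M}\def\cP{\mathcal P}\def\cT{\mathcal T}
\def\cK{\mathcal K}\def\cR{\mathcal R}\def\cU{\mathcal U}\def\cL{\mathcal L}
\def\we{\mathfrak e}\def\fg{\mathfrak g}\def\fs{\mathfrak s}
\def\sm{\mathsf m}\def\sF{\mathsf F}\def\bx{\mathbf x}
\def\la{\langle}\def\ra{\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step #1.}}

\begin{document}
\title[Exact asymptotics for the parabolic Anderson model]{Exact large time asymptotics and the shape of the peaks for the parabolic Anderson model with space and time correlated noise}
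\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Skorohod solution of the parabolic Anderson model on $\RR^\ell$ with a self-similar Gaussian noise that is fractional in time and possibly rough in space. Its moments were known only on the logarithmic scale. When the temporal Hurst index exceeds $3/4$, we determine every real moment of order $p>1$, and the upper tail, up to a factor $1+o(1)$. The threshold $3/4$ is sharp, and below it we find the order of the next term. For all temporal Hurst indices in $(1/2,1]$, the peaks that carry the $p$th moment converge to a single deterministic profile. This profile is given by the maximizer of a time-space variational problem, which we show to be unique and nondegenerate.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the large values of the solution to
\begin{equation}\label{SHE}
\frac{\partial u}{\partial t}=\frac12\Delta u+u\diamond\dot W,\qquad u(0,\cdot)=1,
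\end{equation}
where $t\ge0$, $x\in\RR^\ell$, and the product is taken in the Skorohod sense. The noise is centered and Gaussian, with
\[
\EE[\dot W(t,x)\dot W(s,y)]=|t-s|^{-\alpha_0}\gamma(x-y),\qquad \gamma(x)=\int_{\RR^\ell}e^{i\xi\cdot x}\mu(d\xi).
\]
We always assume the scaling condition
\begin{itemize}
\item[(S)] $\alpha_0\in[0,1)$, and $\mu$ has an even, locally integrable, a.e.\ positive density $f$, homogeneous of degree $\alpha-\ell$ for some $\alpha\in(0,2)$,
\end{itemize}
together with one of the following:
\begin{itemize}
\item[(H.1)] $\ell=1$ and $1<\alpha<3/2$;
\item[(H.2)] $\gamma$ is a nonnegative measure.
\end{itemize}
The temporal Hurst index is $H_0=1-\alpha_0/2$. Condition (H.1) describes the rough noise with spatial Hurst index in $(\frac14,\frac12)$. Condition (H.2) covers the Riesz kernels, the kernels $\prod_i|x_i|^{-\alpha_i}$, and white noise on the line.

Huang, L\^e and Nualart \cite{HLN} constructed the solution for both types of noise. They bounded its Lyapunov exponents and used the bounds to estimate the speed of the intermittent peaks. The exponents are expressed through $a=\frac{4-\alpha-2\alpha_0}{2-\alpha}$ and the variational quantity of \cite{CHSX},
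\begin{equation}\label{M}
\cM=\sup_g\left\{\frac12\int_{[0,1]^2}\!\int_{\RR^{2\ell}}\frac{\gamma(x-y)}{|s-r|^{\alpha_0}}g_s^2(x)g_r^2(y)\,dxdydsdr-\frac12\int_0^1\|\nabla g_s\|_2^2\,ds\right\},
\end{equation}
where $\|g_s\|_2=1$ for all $s$. For the standard examples and real $p\ge2$, the works \cite{Chen17,Le,CHSS,Chen19} give
\[
\log\EE u(t,0)^p=(\cL(p)+o(1))\,t^a,\qquad \cL(p)=p(p-1)^{\frac2{2-\alpha}}\cM .
\]
This leaves a factor $e^{o(t^a)}$ undetermined, and it does not say what the peaks look like.

More is known for time-independent potentials with the ordinary product. The peaks of the lattice model are described in \cite{GdH,GKM}. Kim, Kim and Yi \cite{KKY} obtain tails with exact prefactors for white noise on the line. For singular Gaussian potentials, \cite{GLGL} relates the peaks to the maximizers of \eqref{M} with $\alpha_0=0$, and leaves their uniqueness open for product kernels. These works rest on the eigenfunction expansion of the Anderson Hamiltonian, which is not available for \eqref{SHE}. When $\alpha_0=0$ and $\gamma$ is a Riesz kernel, uniqueness is due to Lieb \cite{Lieb} in the Coulomb case and was recently proved in general; see \cite{FLZ,XZZ}.

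After the preliminaries, we prove in Section \ref{s:var} that \eqref{M} has exactly one nonnegative maximizer $(\psi_s)_{s\in[0,1]}$ up to translations, and that it is nondegenerate. We take it even and put $\psi=\psi_0$. Fix a real number $p>1$ and set
\[
T=(p-1)^{\frac2{2-\alpha}}t^a,\qquad \varepsilon_t=\sqrt{t/T}.
\]
Our main results, proved in Sections \ref{s:exact} and \ref{s:shape}, are the following statements as $t\to\infty$.
\begin{itemize}
\item[(i)] If $\alpha_0<\frac12$, then, with the constant $K_p\in(0,\infty)$ given in \eqref{Kp},
\[
\EE u(t,0)^p\sim K_p\,T^{\ell/2}e^{\cL(p)t^a}.
\]
\item[(ii)] If $\alpha_0<\frac12$, $h>0$, and $p$ is the solution of $\cL'(p)=h$, then
\[
\PP\big(u(t,0)>e^{ht^a}\big)\sim\frac{K_p\,T^{\ell/2}}{p\sqrt{2\pi\cL''(p)t^a}}\;e^{-(ph-\cL(p))t^a}.
\]
\item[(iii)] The difference $\log\EE u(t,0)^p-\cL(p)t^a$ is positive and of exact order $T^{2\alpha_0-1}$ if $\alpha_0>\frac12$, and $\log T$ if $\alpha_0=\frac12$.
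\item[(iv)] For every $\alpha_0\in[0,1)$, under the probability proportional to $u(t,0)^p\,d\PP$,
\[
\frac{u(t,\varepsilon_tx)}{u(t,0)}\longrightarrow\frac{\psi(x-\zeta)}{\psi(\zeta)}
\]
in finite-dimensional distributions, where $\zeta$ has density $\psi^p/\|\psi\|_p^p$.
\end{itemize}

The proofs use an infinite-dimensional Laplace method. Section \ref{s:BM} studies Brownian motion in the optimal potential, and Section \ref{s:red} reduces the problem to one centered peak. The general scheme goes back to Bolthausen \cite{Bol}; see \cite{BDT} for Markov processes and \cite{BKM} for the mean-field polaron. Here the potential depends on time, $p$ need not be an integer, and the self-interaction of a path may be infinite. In Section \ref{s:var} we combine concentration-compactness \cite{Lions}, the Fourier rearrangement of \cite{LS}, Ginibre's inequality \cite{Gin} in the Gaussian form of \cite{FP}, and the lattice property of maximizers of supermodular functions \cite{Top}. We also use Maurey's sampling argument \cite{Pis} and Kahane's interpolation \cite{Kah}.

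\section{Preliminaries}
We write $\la x\ra=(1+|x|^2)^{1/2}$, $\hat g(\xi)=\int e^{-i\xi\cdot x}g(x)dx$, and $\mathsf p_t$ for the heat kernel. The symbol $\epsilon(R)$ stands for a quantity that vanishes as $R\to\infty$. Estimates involving $T$ are asserted for large $T$.

\subsection{Potentials}
Put $k(s)=|s|^{-\alpha_0}$ for $|s|\le1$, and write $k(s-r)=\int k_1(s,\tau)k_1(r,\tau)d\tau$. Here $k_1=c|s-\tau|^{-(1+\alpha_0)/2}$ with $\tau\in\RR$ if $\alpha_0>0$, and $k_1=1$ with $\tau\in[0,1]$ if $\alpha_0=0$. Since $k\in L^1$, the kernel $k_1$ defines a compact operator from $L^2[0,1]$ to $L^2(d\tau)$.

Let $\cH$ be the real Hilbert space of $v\in L^2(d\tau\otimes\mu)$ with $v(\tau,-\xi)=\overline{v(\tau,\xi)}$. Its norm is $\|\cdot\|$. We denote by $\Pi_R$ the restriction to $|\xi|\le R$, and put $\|v\|_-=\|e^{-|\xi|^2/2}v\|$. A family $h=(h_s)_{s\in[0,1]}$ of signed measures is represented by $\int_0^1k_1(s,\tau)\hat h_s(\xi)ds$. Thus the first term in \eqref{M} is $\frac12\|g^2\|^2$. The translate of $h$ by $z\in\RR^\ell$ is $h^z$, and $\cP$ is the set of measurable families of sub-probability measures.

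A potential $U$ has \emph{symbol} $m$ if $U(s,x)=\int e^{i\xi\cdot x}m(s,\xi)\mu(d\xi)$. We write $h(U)=\int_0^1\int U(s,x)h_s(dx)ds$. Let $V_v$ be the potential with symbol $m_v(s,\xi)=\int k_1(s,\tau)v(\tau,\xi)d\tau$. Then
\[
\la v,h\ra=h(V_v),\qquad V_h(s)=\int_0^1k(s-r)\,\gamma*h_r\,dr .
\]
Let $\cH_0$ be the dense subspace of those $v$ for which $s\mapsto m_v(s,\cdot)$ is continuous in $L^1(\mu)$. For such $v$, $V_v$ is continuous and vanishes at infinity. For a potential on $\RR^\ell$, let $\|U\|_*$ be its norm as a multiplier from $H^1$ to $H^{-1}$, and let
\[
\lambda(U)=\sup_{\|g\|_2=1}\left\{\int Ug^2-\tfrac12\|\nabla g\|_2^2\right\}.
\]

\begin{lemma}\label{l:form}
There is $\varsigma\in(0,1)$ such that $\int|\hat g|*|\hat h|\,d\mu\le C\|g\|_{H^\varsigma}\|h\|_{H^\varsigma}$. The same integral over $|\xi|>R$ is at most $\epsilon(R)\|g\|_{H^1}\|h\|_{H^1}$. A potential with symbol $m$ satisfies $\|U\|_*\le C\min(\|m\|_\infty,\|m\|_{L^2(\mu)})$, and $C$ can be replaced by $\epsilon(R)$ if $m=0$ for $|\xi|\le R$.
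\end{lemma}
\begin{proof}
Under (H.1), use $f(\xi+\eta)\le C\la\xi\ra^{\alpha-1}\la\eta\ra^{\alpha-1}$ and take $\varsigma>\alpha-\frac12$. Under (H.2), take $\varsigma>\alpha/2$. Since $\la\cdot\ra^{-2\varsigma}$ is a mixture of Gaussians and $\gamma\ge0$, the integral $\int\la\xi-\eta\ra^{-2\varsigma}\mu(d\xi)$ is largest at $\eta=0$, where it is finite. Schur's test gives the first claim. The second follows because one of the two frequencies exceeds $R/2$. For the last, use also $|\widehat{gh}|\le\|g\|_2\|h\|_2$.
\end{proof}

We call a $T$-dependent potential \emph{small} if it is a sum $U_1+U_2$ of the following kind. First, $\sup|U_1|\to0$. Second, $U_2$ has a symbol for which $m^*=\sup_s|m(s,\cdot)|$ is uniformly bounded and $\int m^*e^{-|\xi|^2}d\mu\to0$. Uniformity in any further parameters is understood. By Lemma \ref{l:form}, a small potential satisfies $\sup_s\|U(s)\|_*\to0$. For $h\in\cP-\cP$, the symbol $m_h$ is uniformly bounded and uniformly H\"older in $s$. Hence, for such $h$,
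\begin{equation}\label{small}
\|h\|_-\to0\quad\Longrightarrow\quad V_h\text{ is small, and }\la v,h\ra\to0\text{ for each }v\in\cH_0 .
\end{equation}

\subsection{Brownian bridges and the Feynman--Kac formula}
Let $\tilde B$ be a Brownian bridge of duration $\tau$ with arbitrary endpoints, and $B_{0,\tau}$ the bridge from $0$ to $0$. If the symbol of $U$ is bounded by $m^*(\xi)$, expanding the exponential gives
\begin{equation}\label{bridge}
\Big|Ee^{\int_0^\tau U(r,\tilde B_r)dr}-1\Big|\le\sum_{n\ge1}\int_{0<r_1<\dots<r_n<\tau}\int e^{-\frac12{\rm Var}\sum_j\xi_j\cdot B_{0,\tau}(r_j)}\prod_{j=1}^nm^*(\xi_j)\mu(d\xi_j)\,dr .
\end{equation}
This series converges for every constant $m^*$; see \cite[Lemmas 9.1 and 9.4]{HLNa} and \cite[proof of Proposition 4.1]{HLN}. By dominated convergence, for fixed $\tau$ and small $U$ the left side tends to $0$, uniformly in the endpoints.

From now on $W$ is an isonormal process on $\cH$, and $\we(v)=e^{W(v)-\|v\|^2/2}$. Let $B$ be a Brownian motion started at $x$ under $P_x$, and put
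\[
L=(\delta_{B_{Ts}})_{s\in[0,1]},\qquad\kappa=\frac1{p-1},\qquad N=\sqrt{\kappa T}.
\]
For a set $A$ of paths, define $Z[A](x)=E_x[1_A\we(NL)]$. We write $Z(x)$ when there is no restriction.

In general $L\notin\cH$. In formulas containing $\we(\cdot)$, or the inner product of two occupation measures, it is understood that $\Pi_R$ is applied and that $R\to\infty$ with $T$ fixed. By \eqref{bridge}, $\la\Pi_RL,L'\ra$ converges with all exponential moments for independent paths. So the limits exist in every $L^n$, and our estimates pass to the limit. Comparing with the chaos expansion in \cite[Section 3]{HLN}, and using Brownian scaling and $t^{2-\alpha_0}(T/t)^{\alpha/2}=N^2$, we have
\[
\big(u(t,\varepsilon_tx)\big)_{x\in\RR^\ell}\overset{d}{=}\big(Z(x)\big)_{x\in\RR^\ell}.
\]

\begin{lemma}\label{l:energy}
Let $U$ be the sum of a function bounded by $C_0$ and a potential whose symbol is bounded by $C_0$. Then, for all $x$ and with $C=C(C_0)$,
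\[
E_x\big[e^{TL(U)}\la B_T\ra^{-\ell}\big]\le C\exp\left\{T\int_0^1\lambda(U(s))ds\right\}.
\]
If $U$ is a fixed bounded potential plus a small one, then for large $T$ the constant does not depend on the small one.
\end{lemma}
\begin{proof}
By \eqref{bridge}, the Feynman--Kac density $\phi_r$ satisfies $\phi_1\le C\mathsf p_1(\cdot-x)$. For $r\ge1$ we have $\frac d{dr}\|\phi_r\|_2^2\le2\lambda(U(r/T))\|\phi_r\|_2^2$. It remains to note that $\la\cdot\ra^{-\ell}\in L^2$ and that $\lambda(U(s))$ is bounded below.
\end{proof}

\subsection{A moment inequality}
The next lemma replaces the moment formula when the order is not an integer. Primes denote independent copies.

\begin{lemma}\label{l:split}
Let $1<\theta\le r$, let $\sm$ be a measure of mass at most $C_0$, and let $\mathcal Z=\int w\,\we(X)\,d\sm$, with $w\ge0$ and $X$ valued in $\cH$. There are $A=A(\theta,r)$ and $C=C(\theta,r,C_0)$ such that, for every orthogonal projection $P$,
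\[
\EE[\mathcal Z^r\,|\,PW]^{1/r}\le C\,\Xi\,\|w\,\we(PX)\|_{L^\theta(\sm)},\qquad
\|\mathcal Z\|_r\le C\,\Xi\,\big\|we^{\frac{r-1}2\|PX\|^2}\big\|_{L^\theta(\sm)},
\]
where $\Xi=1+\iint e^{A\la X,P^\perp X'\ra}d\sm\,d\sm$.
\end{lemma}
\begin{proof}
With $n=\lceil r\rceil$,
\[
\EE[\mathcal Z^n|PW]=\int\prod_jw_j\we(PX_j)\prod_{i<j}e^{\la X_i,P^\perp X_j\ra}\,d\sm^{\otimes n}.
\]
Separate the two products by H\"older's inequality, and then separate the $\binom n2$ factors of the second. This gives the first bound, with $A=\binom n2\theta/(\theta-1)$. The second follows from Minkowski's inequality.
\end{proof}

\section{Uniqueness and nondegeneracy of the maximizer}\label{s:var}
For $\nu\in\cP$ with $I(\nu):=\frac12\int_0^1\|\nabla\sqrt{\nu_s}\|_2^2ds<\infty$, put $F(\nu)=\frac12\|\nu\|^2-I(\nu)$. We define $\cM=\sup F$. The maximizer will have full mass, so this agrees with \eqref{M}. Spreading out the mass shows that $\lambda(V_v(s))\ge0$. Therefore
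\begin{equation}\label{dual}
J(v):=\int_0^1\lambda(V_v(s))ds-\tfrac12\|v\|^2=\sup_\nu\left\{F(\nu)-\tfrac12\|v-\nu\|^2\right\},\qquad\sup J=\cM .
\end{equation}

\begin{theorem}\label{t:unique}
We have $0<\cM<\infty$, and $F$ has a unique maximizer $\rho=(\psi_s^2)$ up to translations. It can be chosen with $\hat\psi_s>0$, and then $\psi_0=\psi_1=:\psi$. For every maximizing sequence, $\inf_z\|\nu_n-\rho^z\|\to0$.

The map $V=V_\rho:[0,1]\to C_0(\RR^\ell)$ is continuous and of bounded variation, and $\lambda_s:=\lambda(V(s))>0$. The functions $\psi_s$ are the normalized positive ground states of $H_s=\frac12\Delta+V(s)$, and they form a bounded set in the Schwartz space.
\end{theorem}
\begin{proof}
\step1 Lemma \ref{l:form} gives
\begin{equation}\label{apriori}
\|\nu\|^2\le C(1+I(\nu))^\varsigma,\qquad\|\Pi_R^\perp\nu\|^2\le\epsilon(R)(1+I(\nu)).
\end{equation}
The dilation $\nu^{(c)}_s(x)=c^\ell\nu_s(cx)$ multiplies $\|\nu\|^2$ by $c^\alpha$ and $I$ by $c^2$. Hence $0<\cM<\infty$, $I$ is bounded along maximizing sequences, and every maximizer satisfies
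\begin{equation}\label{virial}
\|\rho\|^2=\frac{4\cM}{2-\alpha}.
\end{equation}
The Fisher information $I$ is subadditive, and lower semicontinuous for vague convergence on $[0,1]\times\RR^\ell$. Consider a sequence along which $I$ is bounded. Vague convergence implies weak convergence in $\cH$, by testing against $\cH_0$. Narrow convergence implies strong convergence, by \eqref{apriori} and the compactness of $k_1$. Moreover, truncating $k$ and using that the Fourier transform of $1_{|\xi|\le R}\,\mu$ vanishes at infinity, we get
\[
\|\nu\|^2\le\delta+C_\delta\sup_z\nu([0,1]\times B(z,1))\qquad\text{for every }\delta>0 .
\]
So if $\|\nu_n\|\not\to0$, some translates of $\nu_n$ have a nonzero vague limit point. We will also use that, by homogeneity,
\begin{equation}\label{low}
\int\Theta(\xi)e^{-R|\xi|^2/2}\mu(d\xi)\sim c\,\Theta(0)R^{-\alpha/2}\qquad(R\to\infty)
\end{equation}
for bounded continuous $\Theta$ with $\Theta(0)>0$.

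\step2 Let $\nu_n$ be maximizing. After translating and extracting, $\nu_n\to\rho\ne0$ vaguely. A smooth partition of unity at a slowly growing radius gives $\nu_n=\nu_n'+\nu_n''$, with $\nu_n'\to\rho$ narrowly, $\nu_n''\to0$ vaguely, and $I(\nu_n')+I(\nu_n'')=I(\nu_n)+o(1)$. For any $z_n$,
\[
\cM\ge F\big(\nu_n'+(\nu_n'')^{z_n}\big)\ge F(\nu_n)+\la\nu_n',(\nu_n'')^{z_n}\ra-o(1).
\]
If $\|\nu_n''\|\not\to0$, we obtain a nonzero $\tilde\rho\in\cP$ with $\la\rho,\tilde\rho^z\ra\le0$ for all $z$. Integrating against $\mathsf p_R(z)$ contradicts \eqref{low}. Thus $\nu_n\to\rho$ in $\cH$, and $\rho$ is a maximizer.

\step3 Let $\rho=(\psi_s^2)$ be any maximizer and $V=V_\rho$. Testing with $g^2=\mathsf p_R$, and using \eqref{low} and $\alpha<2$, gives $\lambda_s>0$ for every $s$. Since
\[
\cM=F(\rho)\le\int_0^1\|\psi_s\|_2^2\,\lambda_s\,ds-\tfrac12\|\rho\|^2\le J(\rho)\le\cM,
\]
almost every $\psi_s$ is a normalized ground state of $H_s$. By Lemma \ref{l:form}, these functions are bounded in $H^1$. If they are bounded in $H^{n+1}$, the lemma bounds $\int\la\xi\ra^n|\hat\rho_s|d\mu$. Then $V(s)$ is bounded in $C_b^n$, and $\psi_s$ in $H^{n+2}$. In particular $\rho$ and all its spatial derivatives belong to $\cH_0$. Hence $\lambda_s$ is a simple eigenvalue with a uniform spectral gap, and $\psi_s$ is continuous in $s$ and decays exponentially, uniformly in $s$. The Schwartz bounds follow by interpolation.

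The gap and Lemma \ref{l:form} give $\|\gamma*(\rho_s-\rho_r)\|_\infty\le C\|V(s)-V(r)\|_\infty$. Let $\omega(\delta)=\int_0^{1-\delta}\|V(s+\delta)-V(s)\|_\infty ds$. Writing $k$ as a Lipschitz function plus a function of $L^1$ norm $\eta$, we find $\omega(\delta)\le C_\eta\delta+C\eta(\omega(\delta)+\delta)$. So $\omega(\delta)\le C\delta$, and $V$ has bounded variation.

\step4 For real $g$,
\begin{equation}\label{quartic}
\|g^2\|^2=c\int k(s-r)\,\hat g_s(\xi_1)\hat g_s(\xi-\xi_1)\overline{\hat g_r(\xi_2)\hat g_r(\xi-\xi_2)}\,d\xi_1d\xi_2\,\mu(d\xi)\,dsdr .
\end{equation}
Replacing $\hat\psi_s$ by $|\hat\psi_s|$ preserves $I$ and does not decrease \eqref{quartic}, so it produces a maximizer $\rho^\sharp$. By analyticity $|\hat\psi_s|>0$ a.e., and therefore $m_{\rho^\sharp}>0$. The eigenvalue equation for $\rho^\sharp$ reads $(\lambda^\sharp_s+|\xi|^2/2)|\hat\psi_s|=(fm_{\rho^\sharp}(s,\cdot))*|\hat\psi_s|$. It shows that $|\hat\psi_s|>0$ everywhere. Equality in \eqref{quartic} now forces the continuous phases $e_s=\hat\psi_s/|\hat\psi_s|$ to satisfy $e_s(\xi_1)e_s(\xi-\xi_1)=e_r(\xi)$. Thus $e_s(\xi)=e^{-i\xi\cdot z}$ with $z$ independent of $s$. Every maximizer is therefore a translate of one with $\hat\psi_s>0$.

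\step5 If $U,U_1,U_2$ have nonnegative, even, $\mu$-integrable symbols, then
\begin{equation}\label{ginibre}
\lambda(U+U_1+U_2)+\lambda(U)\ge\lambda(U+U_1)+\lambda(U+U_2).
\end{equation}
Indeed, $\lambda(U)=\lim r^{-1}\log E_0e^{\int_0^rU(B)}$. So it suffices to show that $\int_0^rU_1(B)$ and $\int_0^rU_2(B)$ have nonnegative covariance under any such weight $e^{\int_0^r U(B)}$. Write the covariance with two independent copies $B,B'$. The processes $B^\pm=(B\pm B')/2$ are i.i.d., and
\begin{align*}
\cos\xi\cdot B+\cos\xi\cdot B'&=2\cos(\xi\cdot B^+)\cos(\xi\cdot B^-),\\
\cos\xi\cdot B'-\cos\xi\cdot B&=2\sin(\xi\cdot B^+)\sin(\xi\cdot B^-).
\end{align*}
After expanding the exponential, the covariance is an integral of squares. This is Ginibre's argument.

Let $\rho,\tilde\rho$ be two maximizers as in Step 4, seen as positive functions of $(\tau,\xi)$. Since $k_1\ge0$, inequality \eqref{ginibre} gives
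\[
J(\rho\vee\tilde\rho)+J(\rho\wedge\tilde\rho)\ge J(\rho)+J(\tilde\rho)=2\cM .
\]
So $\rho\vee\tilde\rho$ maximizes $J$. By \eqref{dual} and Step 2, its norm is given by \eqref{virial}, as are those of $\rho$ and $\tilde\rho$. Hence $\rho=\tilde\rho$. Time reversal gives $\psi_0=\psi_1$.
\end{proof}

Let $\cR_s$ be the inverse of $\lambda_s-H_s$ on $\psi_s^\perp$, extended by $\cR_s\psi_s=0$. It is bounded from $H^{-1}$ to $H^1$, uniformly in $s$. Put $q_s(U)=2\la U\psi_s,\cR_sU\psi_s\ra_{L^2}$. For $\|U\|_*$ small enough,
\begin{equation}\label{pert}
\lambda(V(s)+U)=\lambda_s+\int U\rho_s+\big(\tfrac12+O(\|U\|_*)\big)q_s(U).
\end{equation}
The upper bound follows by writing $g=b\psi_s+\chi$ with $\chi\perp\psi_s$ and completing the square in $\chi$. For the lower bound, test with $\psi_s+\cR_sU\psi_s$. Let $\cK=L^2([0,1]\times\RR^\ell)$, and define $G:\cH\to\cK$ and $S:\cH\to\cH$ by
\[
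(Gv)(s)=\sqrt2\,\cR_s^{1/2}(V_v(s)\psi_s),\qquad S=G^*G .
\]
Then $\la v,Sv\ra=\int_0^1q_s(V_v(s))ds$, and $Sv$ is represented by the family $2\psi_s\cR_s(V_v(s)\psi_s)$.

\begin{theorem}\label{t:nondeg}
The operator $S$ is compact, $0\le S\le1$, and $\ker(1-S)$ is spanned by $\partial_1\rho,\dots,\partial_\ell\rho$.
\end{theorem}
\begin{proof}
By Lemma \ref{l:form}, $\|G\Pi_R^\perp\|\to0$. Replacing $k_1$ by a finite-rank approximation makes $G\Pi_R$ Hilbert--Schmidt. So $G$ is compact. Since $\rho$ maximizes $J$, \eqref{pert} gives $S\le1$.

Differentiating the eigenvalue equation in $x$ gives $S\partial_i\rho=\partial_i\rho$. The potential of $c^{2-\alpha}\rho^{(c)}$ is $c^2V(s,cx)$, whose ground state density is $\rho^{(c)}$. Differentiating at $c=1$, with $\dot\rho=\partial_c\rho^{(c)}|_{c=1}$, we get
\begin{equation}\label{scal}
(1-S)\dot\rho=(2-\alpha)S\rho,\qquad\la\rho,\dot\rho\ra=\tfrac\alpha2\|\rho\|^2 .
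\end{equation}

As $S$ commutes with $x\mapsto-x$, it suffices to consider even and odd solutions of $Sv=v$. Even elements of $\cH$ are real functions, and by \eqref{ginibre} and \eqref{pert}, $S$ preserves their positivity. So if $v$ is even, its absolute value $\tilde v$ also satisfies $S\tilde v=\tilde v$. Pairing \eqref{scal} with $\tilde v$ gives $\la\rho,\tilde v\ra=0$. Since $\rho(\tau,\xi)>0$, we get $v=0$.

If $v$ is odd, then $\phi_s=\cR_s(V_v(s)\psi_s)$ is odd and $v=2\psi_\cdot\phi_\cdot$. The form
\[
\mathcal B(\phi)=\int_0^1\la\phi_s,(\lambda_s-H_s)\phi_s\ra ds-2\|\psi_\cdot\phi_\cdot\|^2
\]
is continuous on $L^2([0,1];H^1)$ and vanishes at this $\phi$. Write $\hat\phi_s=i\vartheta_s\hat\psi_s$ with $\vartheta_s$ real and odd. For any bounded odd $\vartheta$, the functions $\hat g_s=e^{i\eta\vartheta_s}\hat\psi_s$ satisfy $F(g^2)=\cM-\eta^2\mathcal B(\phi)+o(\eta^2)$. Computing $F(g^2)$ from \eqref{quartic} instead gives
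\[
\mathcal B(\phi)=\frac14\int\big(\vartheta_s(\xi_1)+\vartheta_s(\xi-\xi_1)-\vartheta_r(\xi_2)-\vartheta_r(\xi-\xi_2)\big)^2d\varpi,
\]
where $\varpi$ is the measure in \eqref{quartic} for $g=\psi_\cdot$. It has an a.e.\ positive density. For unbounded $\vartheta$, truncation and Fatou's lemma give the same relation with ``$\ge$''. So the integrand vanishes a.e. Differentiating in the sense of distributions shows that $\vartheta_s$ is linear and independent of $s$. Hence $v$ is a linear combination of the $\partial_i\rho$.
\end{proof}

We denote by $Q$ the projection onto $\ker(1-S)$, and we put
\[
\fg_{ij}=\la\partial_i\rho,\partial_j\rho\ra,\qquad\Lambda=\int_0^1\lambda_sds=\cM+\tfrac12\|\rho\|^2 .
\]
We fix finite-rank projections $P_n\uparrow1$ whose ranges lie in $\cH_0$ and contain $\rho$ and the $\partial_i\rho$.

\section{Brownian motion in the optimal potential}\label{s:BM}
A \emph{tube} is a $T$-dependent set $\cT$ of paths on which $\|L-\rho\|_-\to0$ uniformly. Set
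\[
Y=\sqrt T(L-\rho),\qquad\QQ_x=e^{T(L(V)-\Lambda)}P_x,\qquad\sm_x=1_\cT\la B_T\ra^{-\ell}\,\QQ_x .
\]
By Lemma \ref{l:energy} and \eqref{pert}, every small potential satisfies
\begin{equation}\label{local}
\int e^{\sqrt T\,Y(U)}d\sm_x\le C\exp\left\{\big(\tfrac12+o(1)\big)T\int_0^1q_s(U(s))ds\right\},
\end{equation}
with $C$ independent of $U$ and $x$.

\begin{lemma}\label{l:weight}
For every $n\ge0$, $\QQ_x[\la B_T\ra^n]\le C_n(\la x\ra^{-n}+e^{-cT}\la x\ra^n)$. This remains true if $V$ is replaced by $V+U$ with $\sup|U|\to0$, and $\Lambda$ by $\int_0^1\lambda(V(s)+U(s))ds$. Moreover, for every $n\ge1$ and all $x$,
\begin{equation}\label{weight}
\|\la B_T\ra^\ell\|_{L^n(\sm_x)}\le C_n\la x\ra^{-\ell-1}.
\end{equation}
\end{lemma}
\begin{proof}
The propagator $\cU$ of the potential $V+U-\lambda(V+U)$ is a contraction on $L^2$. Let $V'$ be the restriction of $V+U$ to a large fixed ball $\mathsf B$. The propagator $\cU^0$ obtained by removing $V'$ has kernel at most $e^{-2cr}\mathsf p_r$ over a time $r$. On $[1,T]$ apply Duhamel's formula
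\[
\cU=\cU^0+\int\cU^0V'\cU^0+\iint\cU^0V'\cU V'\cU^0
\]
to the density $\phi_1\le C\mathsf p_1(\cdot-x)$. The first term contributes at most $Ce^{-cT}\la x\ra^n$. For the other two, use
\[
\|1_{\mathsf B}\,\cU^0_{r,1}\phi_1\|_2\le Ce^{-cr}\la x\ra^{-n},\qquad\|1_{\mathsf B}(\cU^0_{T,r})^*\la\cdot\ra^n\|_2\le Ce^{-c(T-r)} .
\]
This proves the first bound. Since $n$ is arbitrary, it gives \eqref{weight} for $|x|\le T^2$. Paths in a tube visit a fixed ball. For $|x|>T^2$ this has probability at most $Ce^{-c|x|^2/T}$, which gives \eqref{weight} again.
\end{proof}

\begin{proposition}\label{p:clt}
Let $U=U_T:[0,1]\to C_b(\RR^\ell)$ be continuous and uniformly bounded, with $\sup_{|s-r|\le2/T}\|U(s)-U(r)\|_\infty\to0$. Then, locally uniformly in $x$,
\[
\QQ_x\big[e^{Y(U)}\big]=\|\psi\|_1\psi(x)\exp\left\{\frac12\int_0^1q_s(U(s))ds\right\}+o(1).
\]
\end{proposition}
\begin{proof}
Put $\tilde V=V+T^{-1/2}U$. Divide $[0,T]$ into $n=\lfloor T\rfloor$ equal intervals, and let $o_j$ be the oscillation of $\tilde V$ on the $j$th. Since $V$ is continuous and of bounded variation, $\sum o_j^2\to0$.

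Let $A_j$ be the propagator of $\tilde V-\lambda(\tilde V)$ on that interval, and $g_j$ the ground state at its left end. The operator $A_j$ is a contraction. It is within $O(o_j)$ of the propagator with frozen potential, which fixes $g_j$ and has norm at most $1-c$ on $g_j^\perp$. By \eqref{pert}, the first-order terms cancel in $\la g_j,A_jg_j\ra=1+O(o_j^2)$. Also $\|g_{j+1}-g_j\|_2\le Co_j$.

For $j\ge1$, write the evolved density as $b_jg_j+\chi_j$ with $\chi_j\perp g_j$. Then
\[
|b_{j+1}-b_j|\le Co_j(o_j+\|\chi_j\|_2),\qquad\|\chi_{j+1}\|_2\le(1-c)\|\chi_j\|_2+Co_j .
\]
Hence $\sum\|\chi_j\|_2^2\le C$, $\chi_n\to0$ and $b_n-b_1\to0$. Since $b_1\to\psi(x)$, the final density tends to $\psi(x)\psi$ in $L^2$. By Lemma \ref{l:weight} it converges in $L^1$ as well. It remains to expand $T\int\lambda(\tilde V(s))ds$ by \eqref{pert}.
\end{proof}

Thus, under the normalized $\QQ_x$, $P_nY$ converges in law to a centered Gaussian vector with covariance $P_nSP_n$. Applying the proposition to $b(s)\cos(\xi\cdot x)$ and $b(s)\sin(\xi\cdot x)$ with $b$ continuous, and using the compactness of $k_1$, we also get
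\begin{equation}\label{lln}
\|L-\rho\|_-\to0\quad\text{in $\QQ_x$-measure, locally uniformly in }x .
\end{equation}

\begin{lemma}\label{l:quad}
Let $\sF=\sF_T$ map $[0,1]\times\RR^\ell$ measurably into a separable Hilbert space, with $\sup\|\sF\|\le T^b$ for some $b<\frac12$. Define $\Sigma$ by $\la e,\Sigma e\ra=\int_0^1q_s(\la\sF(s,\cdot),e\ra)ds$. Assume that $\|\Sigma\|\le1-\delta$, and that $\sup_{s,x}|\la\sF(s,x),Y(\sF)\ra|=o(\sqrt T)$ uniformly on $\cT$. Then, with $C$ independent of $\sF$ and $x$,
\[
\int e^{\frac12\|Y(\sF)\|^2}d\sm_x\le Ce^{C_\delta{\rm Tr}\,\Sigma},\qquad{\rm Tr}\,\Sigma\le C\sup\|\sF\|^2 .
\]
The trace bound holds for every bounded $\sF$.
\end{lemma}
\begin{proof}
The trace bound follows from $q_s(U)\le C\|U\psi_s\|_2^2$. Let $W^*$ be an auxiliary isonormal process and $U=T^{-1/2}W^*(\sF)$. Then $e^{\|Y(\sF)\|^2/2}=E^*e^{\sqrt TY(U)}$.

Fix a path in $\cT$ and tilt the law of $W^*$ by $e^{\sqrt TY(U)}$. Each $U(s,x)$ becomes Gaussian with mean $o(1)$ and variance at most $T^{2b-1}$. Let $\tilde U=U1_{|U|\le\eta}$, where $\eta\to0$ slowly enough. With tilted probability at least $\frac12$,
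\[
T\,L(|U-\tilde U|)\le1\qquad\text{and}\qquad T\|(U-\tilde U)\psi_\cdot\|_\cK\le1 .
\]
The second event, $\Omega_0$, does not depend on the path. Consequently
\[
e^{\|Y(\sF)\|^2/2}\le2e^2E^*\big[1_{\Omega_0}e^{\sqrt TY(\tilde U)}\big].
\]
Integrate over paths and apply \eqref{local} to $\tilde U$. On $\Omega_0$ we have $T\int q_s(\tilde U)\le(1+o(1))T\int q_s(U)+1$. The remaining Gaussian integral is $\det(1-(1+o(1))\Sigma)^{-1/2}$.
\end{proof}

The threshold $\alpha_0=\frac12$ enters through the quantity
\[
\fs_T=1+\int_{1/T}^1s^{-2\alpha_0}ds .
\]

\begin{lemma}\label{l:rem}
For every $A>0$ and all sufficiently large $n$,
\[
\sup_x\iint e^{A|\la Y,P_n^\perp Y'\ra|}\,d\sm_xd\sm_x\le e^{C\fs_T}\qquad(T\ge T(A,n)).
\]
If $\alpha_0<\frac12$, then $S$ is Hilbert--Schmidt and $C$ does not depend on $A$ or $n$.
\end{lemma}
\begin{proof}
Fix the second path. By \eqref{small}, the potential of $\pm AP_n^\perp(L'-\rho)$ is small. So \eqref{local} bounds the integral over the first path by $C\exp(A^2\|GP_n^\perp Y'\|^2)$.

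Write $k=k'+k''$, where $k''=0$ if $\alpha_0<\frac12$ and $k''=k1_{|s|\le1/T}$ otherwise. Let $(e_i)$ be an orthonormal basis of the range of $P_n$. Define $\sF(r,y)\in\cK$ by
\[
\sF(r,y)(s)=\sqrt2\,k'(s-r)\cR_s^{1/2}\big(\gamma(\cdot-y)\psi_s\big)-\sum_iV_{e_i}(r,y)(Ge_i)(s).
\]
Since $\|\gamma\|_*<\infty$, we have
\[
\sup\|\sF\|^2\le C_n\fs_T,\qquad\|GP_n^\perp Y'-Y'(\sF)\|^2\le CT\|k''\|_1^2\le C\fs_T .
\]
On $\cT$, \eqref{small} gives $\sup_s\|Y'(\sF)(s)\|_2=o(\sqrt T)$, while $\int_0^1\|\sF(r,y)(s)\|_2ds\le C_n$. So the last assumption of Lemma \ref{l:quad} holds.

By Schur's test, the operator $\Sigma$ of $\sF$ differs from $(GP_n^\perp G^*)^2$ by $O(\|k''\|_1)$ in norm. Since $G$ is compact, Lemma \ref{l:quad} applies to $2A\sF$ for large $n$. This proves the bound.

If $\alpha_0<\frac12$, the trace bound for the first term of $\sF$ gives ${\rm Tr}(GG^*)^2<\infty$. Then $A^2{\rm Tr}\,\Sigma=A^2\|P_n^\perp SP_n^\perp\|_{HS}^2\le1$ for large $n$, which gives the last assertion.
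\end{proof}

\section{Reduction to a single peak}\label{s:red}

\begin{proposition}\label{p:loc}
Let $\eta>0$. Let $A$ be the set of paths that leave $B(x,T^2)$ before time $T$, or satisfy $\inf_z\|L-\rho^z\|_->\eta$. Then $\|Z[A](x)\|_p\le e^{T(\cM-\delta)}$ for some $\delta=\delta(\eta)>0$.
\end{proposition}
\begin{proof}
We may take $x=0$. There are $\theta\in(1,p)$ and $\delta\in(0,\cM/4)$ such that
\begin{equation}\label{stab}
\int_0^1\lambda(\theta V_v(s))ds-\frac\theta2\|v\|^2\le\cM-4\delta\qquad\text{whenever }\inf_z\|v-\rho^z\|\ge\frac\eta2 .
\end{equation}
Indeed, the left side equals $\sup_\nu\{F(\nu)+\frac{\theta-1}2\|\nu\|^2-\frac\theta2\|v-\nu\|^2\}$. If \eqref{stab} failed, \eqref{apriori} would yield a maximizing sequence staying away from the $\rho^z$, contrary to Theorem \ref{t:unique}.

Apply Lemma \ref{l:split} with $r=p$, $X=NL$, $P=\Pi_R$, $\sm=\la B_T\ra^{-\ell}P_0$ and $w=1_A\la B_T\ra^\ell$. For $R$ large, Lemmas \ref{l:form} and \ref{l:energy} give $\Xi\le Ce^{\delta T}$, and also $\|\Pi_R^\perp L\|_-\le\eta/2$. It remains to show that
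\[
E_0\big[1_A\la B_T\ra^{\theta\ell}e^{\theta T\|\Pi_RL\|^2/2}\big]\le T^Ce^{T(\cM-3\delta)} .
\]
Since $\|\Pi_RL\|$ is bounded, the paths leaving the ball contribute at most $e^{-cT^3}$.

For the other paths in $A$, the vectors $\Pi_RL$ can be covered by $T^C$ balls of any fixed radius. To see this, approximate $k_1$ in operator norm by a smooth finite-rank kernel. Then $\Pi_RL$ becomes an average of a bounded Lipschitz family of vectors indexed by $[0,1]\times B(0,T^2)$. By random sampling, it is within $C/\sqrt n$ of the mean of $n$ of them. Fix $n$ and discretize the index set.

Take balls of radius $\sqrt{\delta/\theta}$ with centers among these vectors. On the ball with center $v$,
\[
\tfrac\theta2\|\Pi_RL\|^2\le L(\theta V_v)-\tfrac\theta2\|v\|^2+\delta .
\]
Lemma \ref{l:energy} and \eqref{stab} complete the proof.
\end{proof}

We now shift the noise. Put
\[
M[A](x)=\QQ_x[1_A\we(\sqrt\kappa\,Y)],\qquad\beta=NW(\rho),\qquad y=e^{T\Lambda+N^2\|\rho\|^2/2}=e^{\cL'(p)t^a},
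\]
where the last equality uses \eqref{virial}. A direct computation and the Cameron--Martin formula give, for nonnegative $\Psi$,
\begin{equation}\label{shift}
\begin{aligned}
Z[A](x)(W+pN\rho)&=y\,e^\beta M[A](x),\\
y^p\,\EE\Psi(W)&=e^{pT\cM}\,\EE\big[e^{-p\beta}\Psi(W+pN\rho)\big].
\end{aligned}
\end{equation}
In particular $\|Z[A]\|_p=e^{T\cM}\|M[A]\|_p$. Jensen's inequality and Proposition \ref{p:clt} then yield
\begin{equation}\label{easy}
\EE Z(0)^p\ge ce^{pT\cM}.
\end{equation}
For a tube $\cT$ and any $r>1$, Lemma \ref{l:split} with $P=0$, \eqref{local} and \eqref{weight} give
\begin{equation}\label{crude}
\|M[\cT](x)\|_r\le C\la x\ra^{-\ell-1}\exp\left\{CT\sup_\cT\int_0^1\|V_{L-\rho}(s)\|_*^2ds\right\}\le\la x\ra^{-\ell-1}e^{o(T)} .
\end{equation}

The next result removes the translation modes. Set
\[
\varphi=(2\pi)^{-\ell/2}e^{-|QW|^2/2},\qquad c_T=(pN)^\ell\sqrt{\det\fg}.
\]
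For fixed $\bx=(x_1,\dots,x_m)$ we write $Z(\bx)=(Z(x_j))_j$ and $\bx-z=(x_j-z)_j$.

\begin{proposition}\label{p:red}
There is $\eta_T\to0$ with the following property. Let $\cT$ be a tube containing $\cT_0=\{\|L-\rho\|_-<\eta_T\}$, and let $M=M[\cT]$. Then $\QQ_x(\cT^c)\to0$ for all $x$. If $\Phi:\RR_+^m\to\RR_+$ satisfies $\Phi(0)=0$ and $|\Phi(b)-\Phi(b')|\le C|b-b'|(|b|+|b'|)^{p-1}$, then
\begin{multline*}
y^p\,\EE\Phi(Z(\bx)/y)=(1+o(1))\,c_Te^{pT\cM}\int_{|z|\le T^3}\EE\big[\varphi\,e^{-p\beta}\Phi(e^\beta M(\bx-z))\big]dz\\+O(T^{-1})\,\EE Z(0)^p .
\end{multline*}
\end{proposition}
\begin{proof}
Call a random variable \emph{negligible} if its $L^p$ norm is $O(T^{-n}e^{T\cM})$ for every $n$. All bounds below are uniform in starting points $|x|\le2T^3$.

\step1 By Proposition \ref{p:loc} and a diagonal argument, there is $\eta'_T\to0$ such that path space splits into sets $A_0,A_1,\dots$, at most $T^C$ in number, with the following properties. The variable $Z[A_0](x)$ is negligible. For $i\ge1$ there is $z_i\in B(x,2T^2)$ with $\|L-\rho^{z_i}\|_-\le\eta_T'$ on $A_i$. By \eqref{crude}, the variables $M[A_i]$, translated by $-z_i$, have $L^{2p}$ norms at most $e^{T\omega_T}$ with $\omega_T\to0$.

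Choose $\epsilon_T\to0$ with $\omega_T+T^{-1/2}=o(\epsilon_T^2)$. Let
\[
X(z)=\frac{W(\rho^z)}{pN},\qquad\Gamma(z)=\la\rho,\rho^z\ra,\qquad\mathcal G_i=\big\{\|X-\Gamma(\cdot-z_i)\|_{C^2(B(z_i,T^4))}\le\epsilon_T\big\}.
\]
The field $X$ is smooth, stationary and Gaussian. After the shift by $pN\rho^{z_i}$, Gaussian concentration bounds the probability of $\mathcal G_i^c$ by $T^Ce^{-cT\epsilon_T^2}$. By \eqref{shift} and the Cauchy--Schwarz inequality, $Z[A_i]1_{\mathcal G_i^c}$ is negligible.

\step2 The function $\Gamma$ vanishes at infinity and has its only maximum at $0$, with Hessian $-\fg$. Choose $c_0$ with $\nabla^2\Gamma\le-\fg/2$ on $B(0,c_0)$, and then $c_1>0$ with $\Gamma<\Gamma(0)-2c_1$ outside this ball. Let $\chi_z=1_{X(z)\ge\Gamma(0)-c_1}$, and let
\[
\varphi_z=(2\pi)^{-\ell/2}e^{-\frac12p^2N^2\nabla X(z)\cdot\fg^{-1}\nabla X(z)},\qquad\mathcal J=c_T\int_{|z|\le T^3}\varphi_z\chi_z\,dz .
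\]
Note that $\varphi_0=\varphi$ and $\mathcal J\le T^C$. Suppose that the starting point is one of the $x_j$. On $\mathcal G_i$, the set $\{\chi_z=1\}$ in this integral lies in $B(z_i,c_0)$ and contains a ball of fixed radius about $z_i$. On $B(z_i,c_0)$ the field $X$ is uniformly concave, with a critical point at $z_i+O(\epsilon_T)$. Laplace's method gives $\mathcal J=1+o(1)$, uniformly on $\mathcal G_i$.

Put $\Phi_y=y^p\Phi(\cdot/y)$, which satisfies the same assumptions as $\Phi$. By Step 1, \eqref{easy} and stationarity, up to an error $O(T^{-1})\EE Z(0)^p$,
\begin{equation}\label{FPid}
(1+o(1))\,\EE\Phi_y(Z(\bx))=\EE[\mathcal J\Phi_y(Z(\bx))]=c_T\int_{|z|\le T^3}\EE\big[\varphi\,\Phi_y(\chi_0Z(\bx-z))\big]dz .
\end{equation}

\step3 Let $\eta_T\to0$ so slowly that $\eta_T'+\sqrt{\epsilon_T}=o(\eta_T)$ and, by \eqref{lln}, $\QQ_x(\cT_0^c)\to0$ for all $x$. We claim that $\varphi^{1/p}(\chi_0Z(x)-Z[\cT](x))$ is negligible. It suffices to consider $\chi_0Z[A_i]-Z[A_i\cap\cT]$ on $\mathcal G_i$.
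\begin{itemize}
\item If $|z_i|\le\sqrt{\epsilon_T}$, then $\chi_0=1$ and $A_i\subset\cT$, so this term vanishes.
\item If $|z_i|>c_0$, then $\chi_0=0$ and $A_i\cap\cT=\emptyset$, so it vanishes again.
\item Otherwise $|\nabla X(0)|\ge c\sqrt{\epsilon_T}$, so $\varphi\le e^{-cT\epsilon_T}$, whereas $\|Z[A_i]\|_p\le e^{T(\cM+\omega_T)}$.
\end{itemize}
This proves the claim. Now use $|\Phi_y(b)-\Phi_y(b')|\le T^{-1}|b|^p+CT^{p-1}|b-b'|^p$, and \eqref{FPid} for the function $|b|^p$, to replace $\chi_0Z$ by $Z[\cT]$ in \eqref{FPid}. Finally apply \eqref{shift}. The shift leaves $\varphi$ unchanged because $Q\rho=0$.
\end{proof}

From now on $\cT$ and $M$ are as in Proposition \ref{p:red}.

\section{Exact asymptotics of the moments and of the tail}\label{s:exact}
Let $e=\rho/\|\rho\|$. We write $\EE_w$ for the expectation given $W(e)=w$, and $\phi$ for the standard normal density.

\begin{lemma}\label{l:ui}
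There is $r>p$ such that $\phi(w)\,\EE_w[\varphi M(x)^r]\le e^{C\fs_T}\la x\ra^{-r(\ell+1)}$ for all $w$ and $x$.
\end{lemma}
\begin{proof}
By Theorem \ref{t:nondeg}, we can choose $r>p$ and $1<\theta<\theta_1<p$ with
\[
\theta_1\kappa(r-1)\|Q^\perp S\|<1,\qquad\theta_1\kappa(r/2-1)<1 .
\]
Apply the first bound of Lemma \ref{l:split} to $\sm_x$, with weight $\la B_T\ra^\ell$, $X=\sqrt\kappa Y$ and $P=P_n$. For large $n$, Lemma \ref{l:rem} gives $\Xi\le e^{C\fs_T}$.

Next use Minkowski's inequality in the coordinates of $PW$ other than $w$. Let $b$ denote a coordinate of $PX$. A coordinate in the range of $Q$ contributes at most $e^{(r/2-1)b^2/2}$, because of the weight $\varphi$. The other integrated coordinates contribute $e^{(r-1)b^2/2}$. The direction $e$ contributes $\phi(w)^{1/r}e^{wb-b^2/2}\le e^{(r-1)b^2/2}$. By H\"older's inequality and \eqref{weight},
\[
\big(\phi(w)\EE_w[\varphi M(x)^r]\big)^{1/r}\le e^{C\fs_T}\la x\ra^{-\ell-1}\left(\int e^{\frac12\|\mathsf AY\|^2}d\sm_x\right)^{1/\theta_1},
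\]
where $\mathsf A\ge0$ and $\mathsf A^2=\theta_1\kappa\big[(r-1)(P-Q)+(r/2-1)_+Q\big]$. We have $\mathsf AY=Y(\sF)$ for a fixed bounded $\sF$, whose operator $\Sigma=\mathsf AS\mathsf A$ has norm less than $1$. Lemma \ref{l:quad} and \eqref{small} bound the integral.
\end{proof}

\subsection{The case $\alpha_0<1/2$}
Let $\sigma_1,\sigma_2,\dots$ be the eigenvalues of $S$ in $(0,1)$, with multiplicity. Define
\begin{multline}\label{Kp}
K_p=\left(\frac{p^2}{2\pi(p-1)}\right)^{\ell/2}\left(\frac{p-1}p\right)^{p\ell/2}\sqrt{\det\fg}\;\|\psi\|_1^p\,\|\psi\|_p^p\\
\times\prod_j(1-\sigma_j)^{-\frac12}\left(1+\frac{\sigma_j}{p-1}\right)^{-\frac{p-1}2}.
\end{multline}
The product converges, since the first-order terms cancel and $\sum\sigma_j^2<\infty$.

\begin{theorem}\label{t:exact}
Assume $\alpha_0<\frac12$ and $p>1$, and let $y=e^{\cL'(p)t^a}$. As $t\to\infty$,
\[
\EE u(t,0)^p\sim K_pT^{\ell/2}e^{\cL(p)t^a},\qquad\PP(u(t,0)>y)\sim\frac{y^{-p}\,\EE u(t,0)^p}{p\sqrt{2\pi\cL''(p)t^a}} .
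\]
Conditionally on $u(t,0)>y$, the field $u(t,\varepsilon_tx)/y$ converges in finite-dimensional distributions to $\mathsf R\,\psi(x-\zeta)/\psi(\zeta)$. Here $\mathsf R$ and $\zeta$ are independent, $\PP(\mathsf R>b)=b^{-p}$ for $b\ge1$, and $\zeta$ has density $\psi^p/\|\psi\|_p^p$.
\end{theorem}
\begin{proof}
\step1 Since $S$ is Hilbert--Schmidt, the centered Gaussian law with covariance $1+\kappa S$ has a density $D$ with respect to the law of $W$. Put $M_n=\EE[M(x)|P_nW]=\QQ_x[1_\cT\we(\sqrt\kappa P_nY)]$. For a fixed value of $P_nW$, the exponential is a bounded continuous function of $P_nY$. By Proposition \ref{p:clt},
\[
M_n\to\|\psi\|_1\psi(x)\,\EE[D|P_nW],\qquad\text{locally uniformly in }P_nW .
\]
Fix a large $n_0$. For $n\ge n_0$, using $\we(P_{n_0}v)\le e^{|P_{n_0}W|^2/2}$, we have
\[
\EE[(M(x)-M_n)^2|P_{n_0}W]\le e^{|P_{n_0}W|^2}\iint_{\cT\times\cT}e^{\kappa\la Y,P_{n_0}^\perp Y'\ra}\big|1-e^{-\kappa\la Y,P_n^\perp Y'\ra}\big|\,d\QQ_xd\QQ_x .
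\]
The integral tends to $0$ as $T\to\infty$ and then $n\to\infty$. This follows from H\"older's inequality, \eqref{weight} and Lemma \ref{l:rem}, in which $A$ is arbitrary and the bound is independent of $A$.

Therefore, whenever $w_T\to w$, the variable $M(x)$ evaluated at $W(e)=w_T$ converges in probability to $\|\psi\|_1\psi(x)D_w$. Here $D_w$ is a version of the section of $D$ at $W(e)=w$. Since the convergence holds for all $w_T\to w$, this version is continuous in probability. Lemma \ref{l:ui} gives uniform integrability of the $p$th powers with the weight $\varphi$. In particular $H(w)=\phi(w)\EE[\varphi D_w^p]$ is continuous.

\step2 Let $w_j$ be the coordinates of $W$ in an eigenbasis of $S$. The density $D$ is the product, over all eigenvalues $\sigma$, of
\[
(1+\kappa\sigma)^{-1/2}\exp\Big\{\frac{\kappa\sigma\,w_j^2}{2(1+\kappa\sigma)}\Big\}.
\]
Since $1-\frac{p\kappa\sigma}{1+\kappa\sigma}=\frac{1-\sigma}{1+\kappa\sigma}$, we obtain
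\[
\EE[\varphi D^p]=(2\pi)^{-\ell/2}(1+\kappa)^{-p\ell/2}\prod_j(1-\sigma_j)^{-1/2}(1+\kappa\sigma_j)^{-(p-1)/2}.
\]
Lemma \ref{l:ui} gives $\phi(w)\EE_w[\varphi M(x)^p]\le C\phi(w)^{1-p/r}\la x\ra^{-p(\ell+1)}$. Proposition \ref{p:red} with $\Phi(b)=b^p$ and dominated convergence now yield
\[
\EE Z(0)^p\sim c_Te^{pT\cM}\|\psi\|_1^p\|\psi\|_p^p\,\EE[\varphi D^p]=K_pT^{\ell/2}e^{pT\cM}.
\]

\step3 Under the probability proportional to $\varphi D^p\,d\PP$, the variable $\beta=N\|\rho\|W(e)$ is a centered Gaussian. By \eqref{scal} and \eqref{virial}, its variance is
\[
\kappa T\Big\la\rho,\frac{1+\kappa S}{1-S}\rho\Big\ra=\kappa T\|\rho\|^2\left(1+\frac{p}{p-1}\,\frac{\alpha}{2(2-\alpha)}\right)=\cL''(p)t^a .
\]
Hence $H(0)/(N\|\rho\|)=\EE[\varphi D^p]\,(2\pi\cL''(p)t^a)^{-1/2}$.

Let $\Phi\ge0$ be bounded, Lipschitz, and zero near the origin. With $w=\beta/(N\|\rho\|)$, the integral in Proposition \ref{p:red} equals
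\[
\frac1{N\|\rho\|}\int_{|z|\le T^3}\int_\RR e^{-p\beta}\phi(w)\,\EE_w\big[\varphi\,\Phi(e^\beta M(\bx-z))\big]d\beta\,dz .
\]
By Lemma \ref{l:ui}, the integrand is at most $Ce^{-p\beta}\min(1,e^{r\beta}\la z\ra^{-r(\ell+1)})$, which is integrable. Pass to the limit by Step 1, and translate $\beta$ by $\log(\|\psi\|_1D_0)$. We get
\[
\frac{y^p\sqrt{2\pi\cL''(p)t^a}}{\EE Z(0)^p}\,\EE\Phi(Z(\bx)/y)\longrightarrow\frac1{\|\psi\|_p^p}\int_{\RR^\ell}\int_\RR\Phi(e^\beta\psi(\bx-z))e^{-p\beta}d\beta\,dz .
\]
Take $x_1=0$ and substitute $\mathsf R=e^\beta\psi(z)$. The limit measure does not charge $\{\mathsf R=1\}$, and gives mass $1/p$ to $\{\mathsf R>1\}$. This proves the last two assertions.
\end{proof}

Since $\cL'$ is a bijection from $(1,\infty)$ onto $(0,\infty)$, statements (i) and (ii) of the introduction follow.

\subsection{The case $\alpha_0\ge1/2$}

\begin{theorem}\label{t:second}
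Assume $\frac12\le\alpha_0<1$ and $p>1$. There are $c,C>0$ such that, for large $t$,
\[
c\,\fs_T\le\log\EE u(t,0)^p-\cL(p)t^a\le C\,\fs_T .
\]
\end{theorem}
\begin{proof}
The upper bound follows from Proposition \ref{p:red} and Lemma \ref{l:ui}, because $\log c_T=O(\fs_T)$. By \eqref{shift}, it remains to bound $\|\bar M\|_p$ from below, where $\bar M=\QQ_0[\we(\sqrt\kappa Y)]$.

The vectors $v_j(\tau,\xi)=c\,1_{|\xi|\le1}\int_j^{j+1}\cos(\omega\tau)d\omega$, $j\ge1$, are orthonormal. Put $d_j=j^{(\alpha_0-1)/2}$. Then $V_{v_j}(s,x)=d_jA_j(s)U(x)$, where $U$ is a fixed nonconstant function in $C_0$ and
\[
A_j(s)=\int_j^{j+1}(\omega/j)^{(\alpha_0-1)/2}\cos(\omega s)\,d\omega .
\]
We have $|A_j|\le1$, $|A_j'|\le j+1$, $\int_0^1A_j^2\ge c$ and $q_s(U)\ge c$. So Proposition \ref{p:clt} applies to every multiple of $A_jU$ along any sequence $j=o(T)$. Let $\bar\QQ$ be the normalization of $\QQ_0$. Arguing by contradiction, we find $\delta,c>0$ such that, for large $T$,
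\[
\bar\QQ(|\la Y,v_j\ra|\ge d_j)\ge c\qquad\text{for all }j\le\delta T .
\]

Let $\mathcal D=\prod_{j\le\delta T}e^{-\eta^2d_j^2/2}\cosh(\eta d_jW(v_j))$, with $0<\eta\le1$. Its factors are independent, have mean one, and are $1+O(\eta^2d_j^2)$ in every $L^n$. Hence $\log\|\mathcal D\|_{p/(p-1)}\le C\eta^4\sum d_j^4$. By Jensen's inequality,
\[
\log\EE[\bar M\mathcal D]=\log\QQ_0\Big[\prod_j\cosh\big(\eta d_j\sqrt\kappa\la Y,v_j\ra\big)\Big]\ge c\eta^2\sum_jd_j^4-C .
\]
Take $\eta$ small and apply H\"older's inequality. Since $\sum_{j\le\delta T}d_j^4\ge c\,\fs_T$, the lower bound follows.
\end{proof}

\section{The shape of the peaks}\label{s:shape}
The profile can be identified for every $\alpha_0$, without knowing the normalization.

\begin{theorem}\label{t:shape}
Let $\alpha_0\in[0,1)$ and $p>1$. If $\Phi:\RR_+^m\to\RR$ is continuous and homogeneous of degree $p$, then
\[
\lim_{t\to\infty}\frac{\EE\,\Phi\big(u(t,\varepsilon_tx_1),\dots,u(t,\varepsilon_tx_m)\big)}{\EE u(t,0)^p}=\frac1{\|\psi\|_p^p}\int_{\RR^\ell}\Phi\big(\psi(x_1-z),\dots,\psi(x_m-z)\big)dz .
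\]
\end{theorem}

Statement (iv) is the case $x_1=0$ and $\Phi(b)=b_1^p\Psi(b/b_1)$, with $\Psi$ bounded and continuous.

\begin{proof}
\step1 We first choose a tube that ignores the beginning of the path. Take $\delta_T\to0$ with
\[
\sup_{\cT_0}\sup_s\|V_{L-\rho}(s)\|_*^2+T^{-1/2}=o(\delta_T).
\]
Let $\cT$ be the open set of paths that agree on $[\delta_TT,T]$ with some path of $\cT_0$. It is a tube containing $\cT_0$.

For $r\le\delta_TT$, define $M_r(x)$ as $M(x)$, but with the path started at $x$ at time $r$, and with $Y$, $L(V)$ and $\Lambda$ restricted to $s\ge r/T$. The proof of \eqref{crude} applies without change on $[r,T]$. Changing $L-\rho$ on $[0,\delta_T]$ changes $\|V_{L-\rho}(s)\|_*$ by at most $C\int_0^{\delta_T}k(s-s')ds'$. The square of this quantity has integral $o(\delta_T)$. Hence
\begin{equation}\label{crude2}
\|M_r(x)\|_p\le\la x\ra^{-\ell-1}e^{o(\delta_TT)} .
\end{equation}

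\step2 Fix $\tau>0$ and put $\cU=e^{\tau(\frac12\Delta+V(0)-\lambda_0)}$. Let $\EE'$ and $\|\cdot\|'$ be the expectation and the $L^p$ norm for the probability proportional to $\varphi\,d\PP$. We claim that
\begin{equation}\label{forget}
\Big|\,\|(\pi_1-\pi_2)M_r\|'-\|(\pi_1-\pi_2)\cU M_{r+\tau}\|'\,\Big|\le o(1)\,\|(\pi_1+\pi_2)\cU M_{r+\tau}\|',
\end{equation}
uniformly in $r\le\delta_TT-\tau$ and in finite measures $\pi_1,\pi_2$ on $\RR^\ell$. Here $\pi M=\int M\,d\pi$.

Under the new probability, $\we(v)=e^{-\|Qv\|^2/4}\we'(\mathsf Kv)$, where $\mathsf K=(1-Q/2)^{1/2}$ and $\we'$ is the Wick exponential of an isonormal process. Split $Y=Y_1+Y_2$ at time $r+\tau$, and put
\[
X_i=\sqrt\kappa\,\mathsf KY_i,\qquad X=\theta X_1+X_2,\qquad\theta\in[0,1].
\]
Let $\mathsf n_i$ be the Feynman--Kac path measure started from $\pi_i$ at time $r$, multiplied by $1_\cT e^{-\kappa\|QY_2\|^2/4}$. Its potential is $V(0)-\lambda_0$ until time $r+\tau$, and $V(s)-\lambda_s$ afterwards. Set
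\[
a_i(\theta)=\int\we'(X)\,d\mathsf n_i,\qquad\mathsf n=\mathsf n_1+\mathsf n_2,\qquad\bar a=a_1+a_2 .
\]
Then $a_i(0)=\pi_i\cU M_{r+\tau}$. On $\cT$ we have $\|QY_1\|=O(T^{-1/2})$ and $\|QY_2\|=o(T^{1/2})$. Since $V$ is continuous, $a_i(1)=(1+o(1))\pi_iM_r$, with a deterministic bound on the $o(1)$.

Let $\Psi$ be homogeneous of degree $p$ and smooth on $\RR_+^2\setminus\{0\}$. Gaussian integration by parts and the Cameron--Martin formula give
\begin{equation}\label{kahane}
\Big|\frac d{d\theta}\EE'\Psi(a_1,a_2)\Big|\le C\,\EE'\iint|\la X_1,X'\ra|\;e^{\la X,X'\ra}\left(\int e^{\la X+X',X''\ra}\we'(X'')\,d\mathsf n\right)^{p-2}d\mathsf n\,d\mathsf n .
\end{equation}
Without the factor $|\la X_1,X'\ra|$, the expectation on the right equals $\EE'\bar a^p$.

Freeze the noise, the second path, and the first path outside $(r,r+\tau)$. The remaining piece of path is a Brownian bridge. Up to a multiplicative constant and a factor between $C_\tau^{-1}$ and $C_\tau$, its weight is
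\[
\mathcal W=e^{\theta\la X_1,X'\ra}\left(\int e^{\theta\la X_1,X''\ra}d\mathsf g\right)^{p-2},
\]
where $\mathsf g$ is a probability measure on $\cT$ that does not depend on the bridge. For each fixed $X''$, the quantity $\la X_1,X''\ra$ is the integral along the bridge of a small potential, by \eqref{small}. The same holds for $X'$. By \eqref{bridge}, all its exponential moments tend to $1$, uniformly, so it tends to $0$ in $L^2$. By Jensen's inequality, $\mathcal W^2$ and $\mathcal W^{-1}$ have bounded expectations. Thus the weighted average of $|\la X_1,X'\ra|$ is $o(1)$, and \eqref{kahane} is at most $o(1)\EE'\bar a^p$.

Taking $\Psi=\bar a^p$ shows that $\EE'\bar a^p$ is constant in $\theta$ up to a factor $1+o(1)$. Approximating $|a_1-a_2|^p$ uniformly on $\{\bar a=1\}$ by smooth functions then proves \eqref{forget}.

\step3 Let $\mathsf Pg=\psi\int\psi g$. As $\tau\to\infty$, $\cU-\mathsf P$ tends to $0$ in norm on $L^2$. It stays bounded on $L^\infty$ and $L^1$, by the proof of Lemma \ref{l:weight} with $n=0$ and by duality. Given $\eta\in(0,\frac1{12})$, interpolation allows us to fix $\tau$ with $\|\cU-\mathsf P\|_{L^p\to L^p}\le\eta$.

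Let $b_j$ and $b_j'$ be the norms of $M_{j\tau}$ and $(1-\mathsf P)M_{j\tau}$ in $L^p(dx\otimes\varphi\,d\PP)$, for $0\le j\le j_*:=\lfloor\delta_TT/\tau\rfloor$. Apply \eqref{forget} with $\pi_1=\delta_x$, and with $\pi_2=\psi(x)\psi(x')dx'$ or $\pi_2=0$. Taking $L^p$ norms in $x$ gives, for $j<j_*$,
\[
b_j'\le2\eta\,b_{j+1},\qquad b_j\ge(1-2\eta)b_{j+1}-b_{j+1}' .
\]
If $b_{j+1}>2b_j$ and $j+2\le j_*$, then $2\eta b_{j+2}\ge b'_{j+1}\ge(\frac12-2\eta)b_{j+1}$, so $b_{j+2}>2b_{j+1}$. Hence $b_1>2b_0$ would imply $b_{j_*}\ge2^{j_*}b_0$. This contradicts \eqref{crude2}, because $b_0\ge T^{-C}$ by Proposition \ref{p:red} and \eqref{easy}.

Therefore $b_1\le2b_0$, and $b_0'\le4\eta b_0$. As $\eta$ is arbitrary, $M(x)$ equals $\psi(x)\int\psi M$ up to a relative error $o(1)$ in $L^p(dx\otimes\varphi\,d\PP)$. For $\Phi\ge0$ homogeneous and Lipschitz on the unit sphere, Proposition \ref{p:red} now gives
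\[
\EE\Phi(Z(\bx))=c_Te^{pT\cM}\,\EE\Big[\varphi\Big(\int\psi M\Big)^p\Big]\left(\int\Phi(\psi(\bx-z))dz+o(1)\right).
\]
Divide by the same formula for $\Phi(b)=b_1^p$. General $\Phi$ follow by linearity and uniform approximation on the sphere.
\end{proof}

\begin{remark}
By Theorem \ref{t:second}, the moment formula of Theorem \ref{t:exact} fails for every $\alpha_0>\frac12$. For $\alpha_0\ge\frac12$ we have determined the order of the correction, but not its constant. Formal perturbation theory suggests an expansion of $\log\EE u(t,0)^p-\cL(p)t^a$ in the powers $T^{1-j(1-\alpha_0)}$, $2\le j<1/(1-\alpha_0)$, followed by a logarithm and a constant. We do not prove such an expansion.
\end{remark}

\end{document}
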